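# Nematic and chiral long-range order in two-dimensional helimagnets

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the $J_1$–$J_3$ Heisenberg model on $\mathbb Z^2$ has an Ising-nematic phase throughout its spiral regime, as predicted by Capriotti and Sachdev. The result holds for classical spins and for all sufficiently large quantum spins, down to zero temperature. It follows from a general theorem on finite-range helimagnets, which also gives chiral order in the helical XY model. Slow rotations join two spirals of the same family at negligible cost. We show that this makes the boundary correction to the free energy much smaller than the energy of a domain wall. The proof uses neither reflection positivity nor a cluster expansion.

## 1 Introduction

Competing exchange interactions can wind the spins of a magnet into spirals. In two dimensions, magnetic order cannot survive at positive temperature [MW]. The system may nevertheless remember the discrete data of a spiral, such as its direction of propagation or its sense of rotation. Such *vestigial* order is a basic prediction of the theory of helimagnets, going back to Villain [V] for planar spins. This paper proves that it occurs.

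The standard example is the $J_1$–$J_3$ Heisenberg model. A configuration $u:\mathbb Z^2\to\mathbb S^2$ has energy

$$
E(u)=\sum_{x\in\mathbb Z^2}\sum_{i=1,2}\Big(J_1(u_x,u_{x+e_i})+J_3(u_x,u_{x+2e_i})\Big). \tag{1.1}
$$

If $J_3>|J_1|/4>0$, the ground states are spirals with wave vector $(\varphi,\varphi)$ or $(\varphi,-\varphi)$, where $\cos\varphi=-J_1/(4J_3)$. In general they are not periodic. The two families are exchanged by a reflection of the lattice, but by no orthogonal transformation of the spins. They are distinguished by the sign of

$$
\sigma_x=(u_x,u_{x+e_1+e_2})-(u_{x+e_1},u_{x+e_2}). \tag{1.2}
$$

Capriotti and Sachdev [CS] predicted that, for classical spins and for large quantum spin $S$, the variable $\sigma$ orders below a temperature of order $S^2$. The evidence comes from Monte Carlo simulations [CS] and from large-$N$ approximations [SSP, OF]. To our knowledge no proof was available, even for classical spins.

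The existing rigorous methods do not reach this model. Discrete order in two-dimensional systems with continuous symmetry was established in [Sh, BCK] by reflection positivity. Arguments of that type extend to reflection positive quantum systems when the rescaled inverse temperature is much smaller than $\sqrt S$ [BCS]. The usual criteria for reflection positivity fail for (1.1). Pirogov–Sinai theory [Z, BKU] and the quantum Peierls argument of [YL] start from discrete reference configurations, whereas here there is a continuum of ground states with soft excitations. A direct Peierls argument is also obstructed, because the symmetry that exchanges the phases moves the interior of a contour.

Our starting point is the variational analysis of Cicalese, Ruf and Solombrino [CRS]. They write the energy of a frustrated $\mathbb S^2$-valued chain as a sum of squares and observe that its set of zeros is connected. Any two spirals can then be joined at arbitrarily small cost, by applying a slowly varying rotation [CRS, Lemma 3.6]. Transitions between disconnected wells have positive cost; see also [CFO] for planar spins in two dimensions. Those results concern the energy alone.

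We turn this dichotomy into a statement about equilibrium states. Write $F(V)$ for the free energy in $V$ with free boundary conditions. For every small $\theta$, at low temperature and large spin, we prove that

$$
f|V|-A\theta\operatorname{Per}(V)\le F(V)\le f|V| \tag{1.3}
$$

for all finite unions $V$ of large blocks, with $A$ independent of $\theta$. A domain wall costs at least $c\sqrt\theta$ per unit length, so (1.3) gives a Peierls estimate.

To prove the lower bound in (1.3), we take a minimal set that violates it. Minimality forces domain walls to be rare in that set. We can then cut the set into ordered pieces and, by slow rotations, insert each piece into an ordered reference state. This yields the bound and hence a contradiction.

The argument applies to finite-range exchange interactions whose optimal wave vectors are non-resonant and related by lattice symmetries. Every connected family of ground states gives rise to its own phase, and every translation-invariant equilibrium state has long-range order (Theorem 4.2). The prediction for (1.1) is Theorem 4.3. We do not determine the critical temperature or the critical exponents, which are also discussed in [CS], and we do not treat small quantum spins.

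Several tools are borrowed. The choice of a cutting layer is De Giorgi's averaging argument. The reference state plays the role of Zahradník's metastable model [Z], and we restrict it to subsets by Shearer's inequality [CGFS]. Lemma 3.4 serves the purpose of exponential localization in [FL]. The passage to infinite volume parallels the one for chessboard estimates in [HP].

## 2 The spin model: preliminary considerations

### 2.1 Basic notation

Spins take values in $\Sigma=\mathbb S^{N-1}$, where $N\in\{2,3\}$. The symbol $\lambda$ denotes the uniform probability on $\Sigma$ and its products. We set $K_R=[-R,R]^2\cap\mathbb Z^2$ and measure lattice distances in the maximum norm. Two configurations are *$\zeta$-close on $X$* if they differ by at most $\zeta$ at every site of $X$.

The number of sites of $X$ is $|X|$. The number of nearest-neighbor pairs with exactly one site in $X$ is $\operatorname{Per}(X)$. Positive constants $c,C$ depend only on the interaction and on $N$. Further dependence is shown by a subscript.

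### 2.2 The energy

Let $J:\mathbb Z^2\to\mathbb R$ be even and finitely supported, with $J(0)=0$. We consider

$$
E(u)=\sum_{x,y}J(x-y)(u_x,u_y),\qquad \widetilde J(k)=\sum_xJ(x)e^{ik\cdot x}.
$$

Let $\mathcal Q=-\mathcal Q\subset(\mathbb R/2\pi\mathbb Z)^2$ be the set of minimizers of $\widetilde J$. Let $G$ be the group of matrices in $GL_2(\mathbb Z)$ that preserve $J$; it acts on $\mathcal Q$ by transposition. We assume the following.

**(H1)** The set $\mathcal Q$ is finite, and $2q\neq0$ for every $q\in\mathcal Q$. Four elements of $\mathcal Q$, with repetitions allowed, sum to zero only if they form two opposite pairs.

**(H2)** The group $G$ acts transitively on $\mathcal Q$.

Since $\mathcal Q$ is finite, the support of $J$ spans $\mathbb R^2$, and therefore $G$ is finite.

### 2.3 Ground states and renormalized energy

By a theorem of Scheiderer [Sc], every nonnegative trigonometric polynomial in two variables is a finite sum of squares of trigonometric polynomials. We can therefore write

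$$
\widetilde J-\min\widetilde J=\sum_j|P_j|^2,\qquad P_j(k)=\sum_{y\in K_r}c_{j,y}e^{ik\cdot y}.
$$

Define

$$
h_x(u)=\sum_j\Big|\sum_yc_{j,y}u_{x+y}\Big|^2,\qquad H_X=\sum_{x:\ x+K_r\subset X}h_x .
$$

On a large discrete torus, $\sum_xh_x$ and $E$ differ by a constant. For (1.1) the decomposition is explicit, as in [CRS]:

$$
h_x=\frac{J_3}{2}\sum_{i=1,2}|u_{x+e_i}-2\cos\varphi\;u_x+u_{x-e_i}|^2 .
$$

A *spiral* is a configuration $x\mapsto \mathsf R(\cos(q\cdot x)e_1+\sin(q\cdot x)e_2)$ with $q\in\mathcal Q$ and $\mathsf R\in SO(N)$. The $SO(N)$-orbits of spirals are the *wells* $\mathcal W_1,\dots,\mathcal W_m$. Thus $m=\#\mathcal Q$ if $N=2$, and $m=\#\mathcal Q/2$ if $N=3$. The wells are compact, disjoint and translation invariant, and $G$ permutes them transitively.

Enlarging $r$, we may assume that their restrictions to $K_r$ are at mutual distance greater than $2\zeta_0$, for some $\zeta_0>0$.

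**Lemma 2.1.** *A configuration satisfies $h_x=0$ for all $x$ if and only if it is a spiral. Moreover, for every finite $X$ and every $\zeta>0$ there are $R,\delta>0$ such that $H_{K_R}(u)<\delta$ implies that $u$ is $\zeta$-close to a spiral on $X$.*

*Proof.* The common zero set of the $P_j$ is $\mathcal Q$, so spirals have zero energy.

Conversely, suppose that all $h_x(u)$ vanish. The Fourier transform of $u$ is then a distribution supported in the finite set $\mathcal Q$. Since $u$ is bounded,

$$
u_x=\sum_{q\in\mathcal Q}a_qe^{iq\cdot x},\qquad a_{-q}=\overline{a_q}\in\mathbb C^N .
$$

Expanding $|u_x|^2=1$ and using (H1) gives $a_q\cdot a_{q'}=0$ whenever $q'\ne-q$, where the product is bilinear. Hence $\operatorname{Re}a_q$ and $\operatorname{Im}a_q$ are orthogonal and of equal length. The planes that they span for different pairs $\pm q$ are mutually orthogonal. As $N\le3$, only one pair occurs, and $u$ is a spiral.

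The last assertion follows by compactness of $\Sigma^{\mathbb Z^2}$. ∎

### 2.4 States and free energy

We treat classical spins, denoted by $S=\infty$, together with quantum spins $S\in\frac12\mathbb N$. In the quantum case $N=3$.

Let $X$ be finite. If $S=\infty$, an operator on $X$ means a bounded measurable function on $\Sigma^X$. In this case $\operatorname{tr}$ is integration against $\lambda$, and $\hat\phi=\phi$.

If $S<\infty$, operators act on $(\mathbb C^{2S+1})^{\otimes X}$ and $\operatorname{tr}$ is the *normalized* trace. Using spin coherent states [L], we set

$$
\hat\phi=\int\phi(u)\,\mathsf e_u\,d\lambda(u),\qquad \mathsf e_u=\bigotimes_{x\in X}(2S+1)|u_x\rangle\langle u_x| .
$$

This map is positive, unital and trace preserving. It is multiplicative on functions of disjoint sets of spins, and $\hat u_x=\mathbf S_x/(S+1)$. Thus $\hat E$ is the Heisenberg Hamiltonian divided by $(S+1)^2$.

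For continuous real functions $\phi,\phi'$ of finitely many spins and continuous $\chi:\mathbb R\to\mathbb R$, we have

$$
\|\hat\phi\,\hat\phi'-\widehat{\phi\phi'}\|\to0,\qquad \|\chi(\hat\phi)-\widehat{\chi\circ\phi}\|\to0\qquad(S\to\infty). \tag{2.1}
$$

The first limit is proved for smooth functions in [BMS] and extends by density. The second follows by polynomial approximation.

A *state* on $X$ is an operator $\rho\ge0$ with $\operatorname{tr}\rho=1$. Its marginals are denoted by $\rho_Y$. We write $\langle O\rangle_\rho=\operatorname{tr}(\rho O)$ and $\rho(\phi)=\langle\hat\phi\rangle_\rho$. The latter defines a probability measure on configurations, which we call the *law* of $\rho$.

Let $\operatorname{Ent}\rho=\operatorname{tr}(\rho\log\rho)\ge0$. It is additive on product states. The set function $Y\mapsto\operatorname{Ent}\rho_Y$ is increasing, and it is supermodular by strong subadditivity [LR]. In particular it is superadditive.

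For a translation-invariant state on a discrete torus $\mathbb T$, Shearer's inequality holds:

$$
\operatorname{Ent}\rho_Y\le\frac{|Y|}{|\mathbb T|}\operatorname{Ent}\rho. \tag{2.2}
$$

Indeed, order the sites and set $d_x=\operatorname{Ent}\rho_{\{y\le x\}}-\operatorname{Ent}\rho_{\{y<x\}}$. Supermodularity gives $\operatorname{Ent}\rho_Y\le\sum_{x\in Y}d_x$, and we average this over the translates of $Y$.

Suppose that orthogonal projections $\Pi_\xi$ sum to $1$, and write $\Pi_\xi\rho\Pi_\xi=\pi_\xi\rho^\xi$ with states $\rho^\xi$. The map $\rho\mapsto\sum\Pi_\xi\rho\Pi_\xi$ does not increase $\operatorname{Ent}$, so

$$
\sum_\xi\pi_\xi\operatorname{Ent}\rho^\xi\le\operatorname{Ent}\rho-\sum_\xi\pi_\xi\log\pi_\xi. \tag{2.3}
$$

At temperature $T=1/\beta$, define

$$
\mathcal F_X(\rho)=\rho(H_X)+T\operatorname{Ent}\rho_X,\qquad F(X)=\min_\rho\mathcal F_X(\rho)=-T\log\operatorname{tr}e^{-\beta\hat H_X}.
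$$

The minimizer is the Gibbs state $\rho^X$.

An *equilibrium state* is a translation-invariant state $\mu$ on $\mathbb Z^2$ such that $\mathcal F_\Lambda(\mu)=F(\Lambda)+o(|\Lambda|)$ along growing squares $\Lambda$. By the variational principle, these are exactly the translation-invariant DLR states, or KMS states in the quantum case. Ergodic equilibrium states exist; see [I, BR].

Finally, for $v\in\Sigma$ and $T\le1$, let $\delta_v$ be the one-site state obtained by quantizing the uniform density on $\{u:|u-v|\le T\}$. Then

$$
\delta_v\le CT^{-2},\qquad \delta_v(|u-v|)\le T+CS^{-1/2}. \tag{2.4}
$$

The second bound follows from $|\langle u|u'\rangle|^2=(1-|u-u'|^2/4)^{2S}$.

## 3 Free energy on unions of blocks

This section proves (1.3). We first fix the scales.

Let $w>10r$ be a large integer, and put $\theta=1/w<\zeta_0$ and $L=w^3$. Let $D$ be the union of the images of $K_L$ under $G$. Next choose a multiple $M$ of $L$, sufficiently large in terms of $\theta$; in particular $D\subset K_{\theta M/8}$. The parameters $T$ and $S$ are chosen last. In this section $o(1)$ denotes a quantity that tends to zero as $T+1/S\to0$, with $\theta$ and $M$ fixed, uniformly in all sets and states.

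Partition $\mathbb Z^2$ into squares of side $M$, called *blocks*, and subdivide these into squares of side $L$, called *cells*. The blocks form a square lattice. We identify an *edge* of this lattice with the union of its two blocks.

A *region* $V$ is a finite union of blocks. Let $\partial V$ be the set of blocks of $V$ that share a side or a corner with a block outside $V$. Then $M\,\#\partial V\le C\operatorname{Per}(V)$.

A site $x$ is *$\alpha$-ordered* if $u$ is $\theta$-close on $x+D$ to an element of $\mathcal W_\alpha$. This holds for at most one $\alpha$. Let $n_x^\alpha$ be the indicator that $x$ is not $\alpha$-ordered. For a block $B$, set

$$
b_B^\alpha=M^{-2}\,\big|\{x\in B:\ x+D\not\subset B\ \text{ or }\ n_x^\alpha=1\}\big| .
$$

This depends only on the spins in $B$, and

$$
\sum_{x\in B}n_x^\alpha\le M^2b_B^\alpha\le\sum_{x\in B}n_x^\alpha+\tfrac12\theta M^2. \tag{3.1}
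$$

We say that $B$ has *type* $\alpha$ if $b_B^\alpha\le\theta$. The types define disjoint closed subsets of $\Sigma^B$.

### 3.1 Energy bounds for transitions between wells

**Lemma 3.1.** *There is $c_1>0$, independent of $\theta$ and $M$, with the following property. Put $\tau=c_1\sqrt\theta\,M$. If $U$ is a block or an edge and $H_U(u)\le\tau$, then all blocks of $U$ have a common type.*

*Proof.* Let $\kappa(x)$ be the index of a well nearest to $u$ on $x+K_r$. Let $U'$ be the rectangle of sites with $x+K_{\theta M/8}\subset U$.

Apply Lemma 2.1 with $(K_{r+1},\zeta_0)$. It shows that the number $d$ of neighboring pairs in $U'$ with different values of $\kappa$ is at most $CH_U$. Applied with $(D,\theta)$, it shows that at most $C_\theta H_U$ sites $x\in U'$ fail to be $\kappa(x)$-ordered.

The function $\kappa$ is nonconstant on at most $d$ rows and at most $d$ columns of $U'$. For small $c_1$ we have $d<M/2$, so there are constant rows and constant columns. Since these intersect, they all carry the same value $\alpha$. Thus $\kappa\ne\alpha$ at no more than $d^2$ sites of $U'$. For each block $B\subset U$ we obtain

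$$
M^2b_B^\alpha\le\tfrac12\theta M^2+C\tau^2+C_\theta\tau .
$$

Choose $c_1$ so that $C\tau^2\le\theta M^2/4$. The last term is at most $\theta M^2/4$ when $M$ is large. ∎

### 3.2 Low energy transitions inside a well

We now use the slow rotation of [CRS] along a boundary of arbitrary shape. Its cost is of order $\theta M$ per block, which is much less than $\tau$.

Let $\mathbb T_n=(\mathbb Z/nM\mathbb Z)^2$. For large $n$, we regard a given region and a neighborhood of it as subsets of $\mathbb T_n$.

**Lemma 3.2.** *Let $V$ be a region, and let $Y$ be the union of the blocks in $\partial V\cup\partial(V^c)$. For every $\alpha$ there is a measurable map $u|_Y\mapsto v|_Y$ such that, with $v=u$ outside $Y$,*

$$
H_{\mathbb T_n}(v)\le H_V(u)+H_{V^c}(u)+CM\sum_{B\subset Y}\big(\theta+b_B^\alpha(u)\big).
$$

*Proof.* Fix $g\in\mathcal W_\alpha$. Call a cell *good* if $u$ is $\theta$-close on it to an element of $\mathcal W_\alpha$. On a good cell, $u$ is $2\theta$-close to $e^Zg$ for an antisymmetric matrix $Z$ with $\|Z\|\le\pi$. We choose $Z$ measurably from a finite net. A cell that is not good contains no $\alpha$-ordered site, so a block $B$ contains at most $(M/L)^2b_B^\alpha$ such cells.

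The *depth* of a cell is its distance, in the lattice of cells, from the cells on the other side of the boundary of $V$. Cells of depth at most $M/L$ lie in $Y$. The depths of touching cells differ by at most one.

For $1\le j<M/L$, define $v^j$ as follows. Keep $u$ on cells of depth greater than $j$, and put $g$ on all other cells. Then, whenever a cell $\Delta$ of depth $j$ shares a side with a good cell $\Delta'$ of depth $j+1$, reset

$$
v^j_y=\exp\big((1-\theta\operatorname{dist}(y,\Delta'))Z\big)\,g_y\qquad\text{for }y\in\Delta,\ \operatorname{dist}(y,\Delta')\le w.
$$

Here $Z$ is the matrix of $\Delta'$. Where two such strips overlap, choose one by a fixed rule.

We estimate $h_x(v^j)$ according to the position of $x+K_r$. If this square lies in the kept cells, then it lies in $V$ or in $V^c$, and the term belongs to $H_V(u)+H_{V^c}(u)$. Every other term vanishes unless the square meets a cell of depth $j$. The remaining nonzero terms fall into three classes.

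1. The site $x$ is within $3w$ of a corner of a cell of depth $j$. These terms contribute at most $Cw^2=C\theta L$ per cell.
2. Away from the corners, the square meets a strip or a good kept cell. On the square, $v^j$ is then $C\theta$-close to a single spiral. Since $h_x$ is a nonnegative quadratic form that vanishes on spirals, $h_x(v^j)\le C\theta^2$. These terms contribute at most $CLw\theta^2=C\theta L$ per cell of depth $j$.
3. Away from the corners, the square meets a kept cell that is not good. There are at most $CL$ terms for each such cell.

The additional energy is therefore at most

$$
C\theta L\,\#\{\text{cells of depth }j\}+CL\,\#\{\text{cells of depth }j+1\text{ that are not good}\}.
$$

This bound depends only on $u|_Y$. Its sum over $j$ is at most $CL(M/L)^2\sum_{B\subset Y}(\theta+b_B^\alpha)$. Take $v=v^j$ for the first $j$ that minimizes it. ∎

We can now compare an arbitrary state with an ordered reference state.

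**Proposition 3.3.** *For $T+1/S$ small there are numbers $f,t\ge0$, both $o(1)$, such that every region satisfies $F(V)\le f|V|$. Moreover, for every state $\rho$ on $V$ and every $\alpha$,*

$$
\mathcal F_V(\rho)\ge f|V|+tM^2\sum_{B\subset V}\big(2\theta-\rho(b_B^\alpha)\big)-CM\sum_{B\in\partial V}\rho(b_B^\alpha)-C\theta\operatorname{Per}(V). \tag{3.2}
$$

*Proof.* *Step 1: the reference state.* Let $f_n(t)$ be the free energy per site on $\mathbb T_n$ of the penalized energy $H_{\mathbb T_n}+t\sum_xn_x^\alpha$. The torus, its energy and the set $D$ are $G$-invariant. Hence $f_n$ does not depend on $\alpha$, by (H2). On $[0,\infty)$ it is smooth, concave and nonnegative.

As a trial state, take $\bigotimes_x\delta_{g_x}$ on a fundamental square, with $g\in\mathcal W_\alpha$. By (2.4) and Markov's inequality,

$$
tf_n'(t)\le f_n(t)\le o(1)+C_\theta/n\qquad(0\le t\le1).
$$

Let $t_n$ be the least $t\ge0$ with $f_n'(t)\le2\theta$. Then $\limsup_nt_n=o(1)$ and $t_nf_n'(t_n)=2\theta t_n$. Along a subsequence,

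$$
t_n\to t,\qquad f_n(t_n)-2\theta t_n\to f,
$$

where $f,t\ge0$ are both $o(1)$.

Let $\mu$ be the penalized Gibbs state at $t_n$. It is translation invariant, and $\mu(n_x^\alpha)=f_n'(t_n)\le2\theta$. By (2.2) and $h_x\ge0$,

$$
\mathcal F_X(\mu)+2\theta t_n|X|\le f_n(t_n)|X|\qquad\text{for all }X\subset\mathbb T_n. \tag{3.3}
$$

Taking $X=V$ and letting $n\to\infty$ gives $F(V)\le f|V|$.

*Step 2: insertion.* Let $\omega=\rho\otimes\mu_{V^c}$. For $u\in\Sigma^Y$, let $\omega^u=\operatorname{tr}_Y(\mathsf e_u\omega)\ge0$. In the classical case this means the density $\omega$ with the spins in $Y$ fixed to $u$. With the map of Lemma 3.2, define the state

$$
\omega'=\int\omega^u\otimes\bigotimes_{x\in Y}\delta_{v_x(u)}\,d\lambda(u).
$$

It has the same marginal on $Y^c$ as $\omega$, and $\omega'\le(CT^{-2})^{|Y|}\,\omega_{Y^c}\otimes1$. Operator monotonicity of the logarithm gives

$$
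\operatorname{Ent}\omega'\le\operatorname{Ent}\rho+\operatorname{Ent}\mu_{V^c}+|Y|\log(CT^{-2}).
$$

To sample the law of $\omega'$, sample the law of $\omega$, apply Lemma 3.2, and perturb each spin in $Y$ according to $\delta_{v_x}$. We have $|Y|\le CM\operatorname{Per}(V)$, and $\mu(b_B^\alpha)\le3\theta$ by (3.1). Together with (2.4), this gives

$$
\omega'(H_{\mathbb T_n})\le\rho(H_V)+\mu(H_{V^c})+CM\sum_{B\in\partial V}\rho(b_B^\alpha)+(C\theta+o(1))\operatorname{Per}(V).
$$

At most $9|Y|$ of the sets $x+D$ meet $Y$. Each of the others lies in $V$ or in $V^c$. Therefore

$$
t_n\sum_x\omega'(n_x^\alpha)\le t_nM^2\sum_{B\subset V}\rho(b_B^\alpha)+2\theta t_n|V^c|+9t_n|Y|.
$$

The penalized free energy of $\omega'$ is at least $f_n(t_n)|\mathbb T_n|$. Insert the last three bounds, and use (3.3) with $X=V^c$ to cancel the contribution of $V^c$. Letting $n\to\infty$ gives (3.2), since $(9t+T\log(CT^{-2}))|Y|=o(1)\operatorname{Per}(V)$. ∎

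### 3.3 Contour bounds from free energy differences

Put $p=(\theta/M)^8$, and define $s>0$ by $2e^{1-s\tau/2}=p^4$. For a block or an edge $U$, set

$$
\psi_U=\min\{1,e^{s(H_U-\tau)}\}.
$$

By Lemma 3.1, $\psi_U=1$ unless the blocks of $U$ have a common type.

**Lemma 3.4.** *Let $T+1/S$ be small. Let $U_1,\dots,U_k$ be disjoint blocks or edges in a region $V$, with union $\Gamma$. If $O_i$ acts on $U_i$ and $0\le O_i\le\hat\psi_{U_i}+\frac12e^{-s\tau}$, then*

$$
\langle O_1\cdots O_k\rangle_{\rho^V}\le p^{4k}\exp\Big(s\big[F(V)-F(V\setminus\Gamma)-k\tau/2\big]\Big).
$$

*Proof.* By (2.1) and $\hat H_{U_i}\ge0$, we have $O_i\le2e^{s(\hat H_{U_i}-\tau)}$. These inequalities can be tensorized. It therefore suffices to show that

$$
\big\langle e^{s\sum_i\hat H_{U_i}}\big\rangle_{\rho^V}\le e^k\,e^{s[F(V)-F(V\setminus\Gamma)]}. \tag{3.4}
$$

Write $H_V=H^0+I$, where $H^0=H_{V\setminus\Gamma}+\sum_iH_{U_i}$. Then $I\ge0$ is a sum of at most $CM^2k$ terms $h_x$. Set $W(\eta)=e^{\eta\hat H^0}e^{-\eta\hat H_V}$. We claim that $\|W(s)\|\le e^k$. For classical spins this is immediate.

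For quantum spins, $\hat H^0$ is a constant plus a finite-range bilinear expression in the $\hat u_x$, with bounded coefficients. Its commutator with a monomial of degree $j$ is a combination of monomials of degree $j+1$, with total absolute coefficient at most $Cj/S$. The $j$-fold commutator with $\hat h_x$ thus has norm at most $C(C/S)^j(j+1)!$. For $0\le\eta\le s$ and large $S$, it follows that

$$
I(\eta):=e^{\eta\hat H^0}\hat Ie^{-\eta\hat H^0}\quad\text{satisfies}\quad\|I(\eta)-\hat I\|\le CM^2ks/S .
$$

Now $W'=-I(\eta)W$ and $\hat I\ge0$. Differentiating the squared norm of $W(\eta)$ applied to a vector gives $\|W(s)\|\le\exp(CM^2ks^2/S)\le e^k$, as claimed.

For $\beta>s$, apply Hölder's inequality for traces, with exponents $\beta/s$, $\infty$ and $\beta/(\beta-s)$, to

$$
e^{s\sum_i\hat H_{U_i}}e^{-\beta\hat H_V}=e^{-s\hat H_{V\setminus\Gamma}}\,W(s)\,e^{-(\beta-s)\hat H_V}.
$$

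The trace is at most $e^ke^{-sF(V\setminus\Gamma)-(\beta-s)F(V)}$. This is (3.4). ∎

We next give each block a label that can be measured. By Tietze's theorem there is a continuous function $z_B:\Sigma^B\to[1,m]$ that equals $\alpha$ on configurations of type $\alpha$. We use translates of one such function for all blocks.

Let $\Pi_B^\alpha$ be the spectral projection of $\hat z_B$ for $[\alpha-\frac12,\alpha+\frac12)$. These projections commute, so every state defines random *labels* $\ell_B\in\{1,\dots,m\}$. An edge is *broken* if its two labels differ. Put $\chi(y)=(1-2|y|)_+$ and $\chi_B^\alpha=\chi(\hat z_B-\alpha)$.

**Lemma 3.5.** *For every edge $U$ and every block $B$,*

$$
\mathbf 1_{\{U\text{ broken}\}}\le\hat\psi_U+o(1), \tag{3.5}
$$

$$
0\le\Pi_B^\alpha-\chi_B^\alpha\le\hat\psi_B+o(1), \tag{3.6}
$$

$$
\hat b_B^\alpha\le\theta+(1-\Pi_B^\alpha)+2\hat\psi_B+o(1). \tag{3.7}
$$

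*Proof.* Write $U=B\cup B'$. Lemma 3.1 gives the pointwise inequalities

$$
1-\sum_\alpha\chi(z_B-\alpha)\chi(z_{B'}-\alpha)\le\psi_U,\qquad 1-\sum_\alpha\chi(z_B-\alpha)\le\psi_B,
$$

$$
b_B^\alpha\le\theta+1-\chi(z_B-\alpha)+\psi_B .
$$

Quantize them using (2.1). Since $0\le\chi_B^\alpha\le\Pi_B^\alpha$ and $\sum_\alpha\Pi_B^\alpha=1$, the first two give (3.5) and (3.6). The third, together with (3.6), gives (3.7). ∎

The next lemma is purely probabilistic. It erases the contours that stay away from the boundary, so that what remains has entropy of the order of the perimeter.

**Lemma 3.6.** *Let $\ell$ be a random labeling of a region $V$. Suppose that any $n$ given edges in $V$ are all broken with probability at most $p^n$. Put $\nu=\#\partial V$. There is a labeling $\xi$ of $V$, which is a deterministic function of $\ell$, such that:*

1. *$\mathbb P(\xi_B\ne\ell_B)\le Cp$ for every block $B$;*
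2. *the expected number of broken edges of $\xi$ is at most $Cp\nu$;*
3. *the Shannon entropy of $\xi$ is at most $C\nu$;*
4. *if $X\subset V$ consists of blocks within a $2\times2$ square and has block distance $d$ from $V^c$, then the labels outside $X$ determine $\xi$, except with probability at most $C2^{-d}$.*

*Proof.* Regard labels as elements of $\mathbb Z/m\mathbb Z$. Declare two edges adjacent if they lie on a common plaquette of the block lattice. A *contour* is a connected component of the set of broken edges.

For a finite connected set $\gamma$ of edges, let $\operatorname{box}(\gamma)$ be its bounding rectangle, enlarged by one block on every side. A given block lies in $\operatorname{box}(\gamma)$ for at most $C^n$ connected sets $\gamma$ of $n$ edges. Call $\gamma$ *inner* if $\operatorname{box}(\gamma)\subset V$, and *outer* otherwise. The box of an outer set of edges in $V$ contains a block of $\partial V$.

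Let $\gamma$ be an inner contour. Consider the function on oriented edges that equals $\nabla\ell$ on $\gamma$ and zero elsewhere. Its circulation around every plaquette vanishes, because a plaquette containing an edge of $\gamma$ lies in $V$ and has all its broken edges in $\gamma$. It is therefore the gradient of a function $\xi_\gamma$ that vanishes outside $\operatorname{box}(\gamma)$. Set

$$
\xi=\ell-\sum_{\gamma\text{ inner contour}}\xi_\gamma .
$$

Then $\nabla\xi$ equals $\nabla\ell$ on the outer contours and zero elsewhere. Summing $(Cp)^n$ over $n$ proves (1), and summing $\nu n(Cp)^n$ proves (2).

The labeling $\xi$ is determined by $\nabla\xi$ and by its values on $\partial V$. Those values have entropy at most $\nu\log m$. For each outer connected set $\gamma$ of $n$ edges, record whether it is a contour and, if so, the values of $\nabla\ell$ on it. This variable has at most $m^n$ nontrivial values, of total probability at most $p^n$. Its entropy is thus at most $Cp^{n/2}$. Summing over $\gamma$ proves (3).

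For (4) we may assume that $d$ is large. Let $\mathcal E_X$ be the set of edges of the plaquettes that meet $X$. Consider the event that some connected set of at least $d/2$ edges meets $\mathcal E_X$ and has all its edges outside $\mathcal E_X$ broken. Its probability is at most $\sum_{n\ge d/2}C^np^{n/2}\le C2^{-d}$.

Outside this event, however $X$ is relabeled, every contour meeting $\mathcal E_X$ has its box in $V$ and disjoint from $\partial V$. All other contours, and the gradients on them, are unchanged by the relabeling. Hence neither $\nabla\xi$ nor $\xi|_{\partial V}$ changes. ∎

### 3.4 The boundary correction to the free energy

**Theorem 3.7.** *There is a constant $A$, depending only on $J$ and $N$, with the following property. If $\theta$ is small, $M$ is large in terms of $\theta$, and $T+1/S$ is small in terms of both, then every region satisfies*

$$
f|V|-A\theta\operatorname{Per}(V)\le F(V)\le f|V| .
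$$

*Proof.* The upper bound is part of Proposition 3.3. None of the constants $C$ below depends on $A$, which is fixed at the end.

Take $\theta$ so small that $6A\theta\le c_1\sqrt\theta/4$. Since $f=o(1)$, every union $\Gamma$ of $k$ blocks or edges satisfies

$$
f|\Gamma|+A\theta\operatorname{Per}(\Gamma)\le k\,(2fM^2+6A\theta M)\le k\tau/2. \tag{3.8}
$$

The lower bound holds for the empty region. Suppose that it fails for some region, and let $V$ be minimal under inclusion with this property. Put $\rho=\rho^V$ and $\nu=\#\partial V$.

*Step 1: walls are rare in $V$.* For a nonempty region $\Gamma\subset V$, minimality gives

$$
F(V)-F(V\setminus\Gamma)\le f|\Gamma|+A\theta\operatorname{Per}(\Gamma).
$$

Lemma 3.4 and (3.8) then give $\rho(\psi_B)\le p^4$ for every block of $V$. Using also (3.5), we see that $k$ disjoint edges are all broken with probability at most $p^{4k}$.

Any $n$ edges include at least $n/4$ disjoint ones, so Lemma 3.6 applies. Let $\Pi_\xi$ be the projection onto a given value of the resulting labeling. Write

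$$
\Pi_\xi\rho\Pi_\xi=\pi_\xi\rho^\xi,\qquad \rho'=\sum_\xi\pi_\xi\rho^\xi .
$$

*Step 2: measuring $\xi$ costs little energy.* Let $\phi$ be a term $h_x$ of $H_V$, or one of the functions $\psi_B$. Let $X$ be the union of the at most four blocks on which it depends, and let $d$ be the block distance from $X$ to $V^c$. We claim that

$$
|\rho'(\phi)-\rho(\phi)|\le C\min\{\sqrt p,\,2^{-d}\}. \tag{3.9}
$$

For classical spins $\rho'=\rho$, and there is nothing to prove.

For a labeling $a$ of $X$, put $\Pi^a=\prod_{B\subset X}\Pi_B^{a_B}$ and $\chi^a=\prod_{B\subset X}\chi_B^{a_B}$. Let $\Xi_{a,a'}$ project onto those labelings of $V\setminus X$ for which $a$ and $a'$ give different values of $\xi$. Then

$$
\hat\phi-\sum_\xi\Pi_\xi\hat\phi\,\Pi_\xi=\sum_{a\ne a'}\Xi_{a,a'}\,\Pi^{a'}\hat\phi\,\Pi^a .
$$

There are at most $m^8$ terms. Since $\Xi_{a,a'}$ commutes with operators on $X$, Lemma 3.6(4) bounds the modulus of the expectation of each term by $C2^{-d}$.

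On the other hand, $\Pi^{a'}\chi^a=0$, so

$$
\Pi^{a'}\hat\phi\,\Pi^a=\Pi^{a'}[\hat\phi,\chi^a]+\Pi^{a'}\hat\phi\,(\Pi^a-\chi^a).
$$

The commutator is $o(1)$ by (2.1), because only finitely many pairs occur up to translation. By (3.6) and Step 1, $\langle(\Pi^a-\chi^a)^2\rangle_\rho\le Cp$. The Cauchy–Schwarz inequality gives the bound $C\sqrt p$, and (3.9) follows.

At most $Cd\nu$ blocks of $V$ have block distance $d$ from $V^c$. Summing (3.9) and using the choice of $p$, we obtain

$$
\rho'(H_V)-\rho(H_V)\le Cp^{1/4}M^2\nu\le\theta\operatorname{Per}(V). \tag{3.10}
$$

Moreover, (3.7), (3.9) and Lemma 3.6(1) give, for every block $B\subset V$,

$$
\sum_\xi\pi_\xi\,\rho^\xi\big(b_B^{\xi_B}\big)\le\theta+\mathbb P(\xi_B\ne\ell_B)+2\rho'(\psi_B)+o(1)\le2\theta. \tag{3.11}
$$

*Step 3: insertion of the ordered pieces.* Let $V_\alpha=V_\alpha(\xi)$ be the union of the blocks with $\xi_B=\alpha$. Since $h_x\ge0$ and $\operatorname{Ent}$ is superadditive, $\mathcal F_V\ge\sum_\alpha\mathcal F_{V_\alpha}$. By (2.3), Lemma 3.6(3) and (3.10),

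$$
F(V)=\mathcal F_V(\rho)\ge\sum_\xi\pi_\xi\sum_\alpha\mathcal F_{V_\alpha}(\rho^\xi)-\theta\operatorname{Per}(V)-CT\nu .
$$

Apply (3.2) to each $V_\alpha$, with index $\alpha$, and average over $\xi$. The volume terms add up to $f|V|$. The terms containing $t$ have a nonnegative sum, by (3.11). By Lemma 3.6(2),

$$
\sum_\xi\pi_\xi\sum_\alpha\operatorname{Per}(V_\alpha)\le\operatorname{Per}(V)+CMp\nu\le C\operatorname{Per}(V).
$$

Every block in $\partial V_\alpha\setminus\partial V$ is within block distance one of a broken edge of $\xi$. Since $b_B^\alpha\le1$, (3.11) and Lemma 3.6(2) give

$$
M\sum_\xi\pi_\xi\sum_\alpha\sum_{B\in\partial V_\alpha}\rho^\xi(b_B^\alpha)\le M(2\theta+Cp)\nu\le C\theta\operatorname{Per}(V).
$$

Altogether, $F(V)\ge f|V|-C_0\theta\operatorname{Per}(V)$, where $C_0$ depends only on $J$ and $N$. With $A=C_0$ this contradicts the choice of $V$. ∎

## 4 Main results for two-dimensional helimagnets

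We keep the parameters of Theorem 3.7. Call an edge *bad* for a configuration if its two blocks do not have a common type.

**Proposition 4.1.** *Under the law of any equilibrium state $\mu$, any $n$ given edges are all bad with probability at most $p^n$.*

*Proof.* Choose $k\ge n/4$ disjoint edges $U_i$ among the given ones, and put $O=\prod_i\hat\psi_{U_i}$. By Lemma 3.1, it suffices to show that $\langle O\rangle_\mu\le p^{4k}$.

In a large square region $\Lambda$, choose block translates $O_1,\dots,O_l$ of $O$ with disjoint supports, with $l/|\Lambda|$ bounded below. Let $\Gamma$ be the union of the supports of any $j$ of them. Theorem 3.7 and (3.8) give

$$
F(\Lambda)-F(\Lambda\setminus\Gamma)\le jk\tau/2+A\theta\operatorname{Per}(\Lambda).
$$

By Lemma 3.4, the product of these $j$ operators has expectation at most $p^{4kj}e^{sA\theta\operatorname{Per}(\Lambda)}$ in $\rho^\Lambda$.

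The $O_i$ commute and lie between $0$ and $1$. For $y>0$ we have $e^{yO_i}\le1+(e^y-1)O_i$, and hence

$$
\log\big\langle e^{y\sum_iO_i}\big\rangle_{\rho^\Lambda}\le sA\theta\operatorname{Per}(\Lambda)+l\,(e^y-1)p^{4k}.
$$

The Gibbs variational principle and the Golden–Thompson inequality give

$$
y\,l\,\langle O\rangle_\mu\le\beta\big[\mathcal F_\Lambda(\mu)-F(\Lambda)\big]+\log\big\langle e^{y\sum_iO_i}\big\rangle_{\rho^\Lambda}.
$$

Divide by $yl$, let $\Lambda$ grow, and then let $y\to0$. ∎

Given $\varepsilon>0$ and $R\ge1$, let $\mathcal O_x^\alpha$ be the event that $u$ is $\varepsilon$-close on $x+K_R$ to an element of $\mathcal W_\alpha$.

**Theorem 4.2.** *Assume (H1) and (H2). For all $\varepsilon>0$ and $R\ge1$ there are $T_0>0$ and $S_0<\infty$ such that the following holds whenever $0<T\le T_0$ and $S_0\le S\le\infty$ (with $S=\infty$ if $N=2$).*

1. *Every equilibrium state has long-range order:*
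$$
\mu\Big(\bigcup_\alpha\big(\mathcal O_0^\alpha\cap\mathcal O_x^\alpha\big)\Big)\ge1-\varepsilon\qquad\text{for all }x\in\mathbb Z^2 .
$$
2. *Every ergodic equilibrium state satisfies $\mu(\mathcal O_0^\alpha)\ge1-\varepsilon$ for some $\alpha$.*
3. *There are $m$ distinct ergodic equilibrium states $\mu^1,\dots,\mu^m$ with $\mu^\alpha(\mathcal O_0^\alpha)\ge1-\varepsilon$.*

*Proof.* Choose $\theta$ so that also $6\theta<\min\{\varepsilon,\frac12\}$ and $L\ge R$. Then $\mathcal O_x^\alpha$ holds whenever $x$ is $\alpha$-ordered.

By Proposition 4.1 and path counting, there is almost surely no infinite dual path of bad edges. A given block is surrounded by a dual circuit of bad edges with probability at most $Cp$. By planar duality, the edges that are not bad form a unique infinite cluster, which contains a given block with probability at least $1-Cp$. All blocks of this cluster have the same type.

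Fix $x$ and a block $B$. The set $B+x$ meets at most four blocks. With probability at least $1-Cp$, these blocks and $B$ have a common type $\alpha$. In that case both $y$ and $y+x$ are $\alpha$-ordered for all but $5\theta M^2$ sites $y\in B$. Averaging over $y$ and using translation invariance, we get

$$
\sum_\alpha\mu(0\text{ and }x\text{ are }\alpha\text{-ordered})\ge1-5\theta-Cp\ge1-6\theta. \tag{4.1}
$$

This proves (1).

Let $\mu$ be ergodic, and put $a_\alpha=\mu(0\text{ is }\alpha\text{-ordered})$. Averaging (4.1) over $x$ gives $\sum_\alpha a_\alpha^2\ge1-6\theta$. Since $\sum_\alpha a_\alpha\le1$, some $a_\alpha$ is at least $1-6\theta$. This proves (2).

The images of $\mu$ under $G$ are ergodic equilibrium states. By (H2) and the invariance of $D$, every index occurs as the dominant one for some image. States with different dominant indices are distinct, because $1-6\theta>\frac12$. This proves (3). ∎

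We now return to the model (1.1).

**Theorem 4.3.** *Let $N=3$ and $J_3>|J_1|/4>0$, and put $\sigma_*=2-J_1^2/(8J_3^2)>0$. For every $\varepsilon>0$ there are $T_0>0$ and $S_0<\infty$ such that, for $0<T\le T_0$ and $S_0\le S\le\infty$, the $J_1$–$J_3$ model has equilibrium states $\mu^\pm$ with*

$$
\big|\langle\hat\sigma_x\rangle_{\mu^\pm}\mp\sigma_*\big|\le\varepsilon .
$$

*Moreover, every equilibrium state satisfies*

$$
\langle\hat\sigma_0\,\hat\sigma_x\rangle_\mu\ge\sigma_*^2-\varepsilon\qquad\text{for all }x\notin K_1 .
$$

*The same bounds hold for the ground states obtained as limits of these states when $T\to0$.*

*Proof.* Up to a constant, $\widetilde J(k)=2J_3\sum_i(\cos k_i-\cos\varphi)^2$, with $\varphi\in(0,\pi)\setminus\{\pi/2\}$. Thus $\mathcal Q$ consists of the four vectors $(\pm\varphi,\pm\varphi)$, and the coordinate reflections give (H2).

Neither $2\varphi$ nor $4\varphi$ vanishes modulo $2\pi$. If four elements of $\mathcal Q$ sum to zero, each coordinate therefore has two plus signs and two minus signs. The two vectors with first coordinate $\varphi$ are then opposite to the other two. This proves (H1).

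On the two wells, $\sigma_x$ equals $2\sin^2\varphi=\sigma_*$ and $-\sigma_*$, respectively. The function $\sigma_x$ is bounded and Lipschitz, and $\hat\sigma_0\hat\sigma_x=\widehat{\sigma_0\sigma_x}$ for $x\notin K_1$. Both estimates follow from Theorem 4.2, with $R=1$ and a smaller $\varepsilon$. They are uniform in $T$, so they pass to weak limits. ∎

**Remark 4.4.** At high temperature the equilibrium state is unique, and $\langle\hat\sigma_x\rangle=0$ by reflection symmetry. Theorem 4.3 therefore proves that the model has a phase transition. For the unscaled quantum Hamiltonian, the ordered range contains all temperatures up to $T_0(S+1)^2$, with $T_0$ independent of $S$.

**Example 4.5.** Consider classical planar spins with the helical energy

$$
\sum_x\Big(-J_0(u_x,u_{x+e_1})+J_1(u_x,u_{x+2e_1})-J_2(u_x,u_{x+e_2})\Big),\qquad 0<J_0<4J_1,\quad J_2>0 .
$$

Here $\mathcal Q=\{(\pm\varphi,0)\}$ with $\cos\varphi=J_0/(4J_1)$, and (H1) and (H2) hold. At low temperature, Theorem 4.2 gives two equilibrium states in which the mean chirality $\mu(u_x\times u_{x+e_1})$ is close to $\sin\varphi$ and $-\sin\varphi$, respectively. This is the chiral order predicted in [V].

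For planar spins with the energy (1.1), the theorem gives four phases, one for each pair of horizontal and vertical chiralities described in [CFO].

## References

[BCK] M. Biskup, L. Chayes, S. A. Kivelson, Order by disorder, without order, in a two-dimensional spin system with $O(2)$ symmetry, *Ann. Henri Poincaré* 5 (2004).

[BCS] M. Biskup, L. Chayes, S. Starr, Quantum spin systems at positive temperature, *Comm. Math. Phys.* 269 (2007).

[BKU] C. Borgs, R. Kotecký, D. Ueltschi, Low temperature phase diagrams for quantum perturbations of classical spin systems, *Comm. Math. Phys.* 181 (1996).

[BMS] M. Bordemann, E. Meinrenken, M. Schlichenmaier, Toeplitz quantization of Kähler manifolds and $gl(N)$, $N\to\infty$ limits, *Comm. Math. Phys.* 165 (1994).

[BR] O. Bratteli, D. W. Robinson, *Operator Algebras and Quantum Statistical Mechanics 2*, 2nd ed., Springer, 1997.

[CFO] M. Cicalese, M. Forster, G. Orlando, Variational analysis of a two-dimensional frustrated spin system: emergence and rigidity of chirality transitions, arXiv:1904.07792.

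[CGFS] F. R. K. Chung, R. L. Graham, P. Frankl, J. B. Shearer, Some intersection theorems for ordered sets and graphs, *J. Combin. Theory Ser. A* 43 (1986).

[CRS] M. Cicalese, M. Ruf, F. Solombrino, Chirality transitions in frustrated $S^2$-valued spin systems, arXiv:1503.04995.

[CS] L. Capriotti, S. Sachdev, Low temperature broken symmetry phases of spiral antiferromagnets, *Phys. Rev. Lett.* 93 (2004); arXiv:cond-mat/0409519.

[FL] J. Fröhlich, E. H. Lieb, Phase transitions in anisotropic lattice spin systems, *Comm. Math. Phys.* 60 (1978).

[HP] D. Hadas, R. Peled, Columnar order in random packings of $2\times2$ squares on the square lattice, arXiv preprint (2022).

[I] R. B. Israel, *Convexity in the Theory of Lattice Gases*, Princeton University Press, 1979.

[L] E. H. Lieb, The classical limit of quantum spin systems, *Comm. Math. Phys.* 31 (1973).

[LR] E. H. Lieb, M. B. Ruskai, Proof of the strong subadditivity of quantum-mechanical entropy, *J. Math. Phys.* 14 (1973).

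[MW] N. D. Mermin, H. Wagner, Absence of ferromagnetism or antiferromagnetism in one- or two-dimensional isotropic Heisenberg models, *Phys. Rev. Lett.* 17 (1966).

[OF] M. C. O'Brien, E. Fradkin, Vestigial nematic order at zero temperature in two-dimensional frustrated quantum antiferromagnets, arXiv:2606.00211.

[Sc] C. Scheiderer, Sums of squares on real algebraic surfaces, *Manuscripta Math.* 119 (2006).

[Sh] S. B. Shlosman, Phase transitions for two-dimensional models with isotropic short-range interactions and continuous symmetries, *Comm. Math. Phys.* 71 (1980).

[SSP] M. Schecter, O. F. Syljuåsen, J. Paaske, Nematic bond theory of Heisenberg helimagnets, arXiv:1705.08917.

[V] J. Villain, A magnetic analogue of stereoisomerism: application to helimagnetism in two dimensions, *J. Physique* 38 (1977).

[YL] C. Yin, A. Lucas, Robust symmetry breaking in gapless quantum magnets, arXiv:2603.13212.

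[Z] M. Zahradník, An alternate version of Pirogov–Sinai theory, *Comm. Math. Phys.* 93 (1984).
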